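\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\DeclareMathOperator{\B}{B}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\Moody}{\mathbb M}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\bf The Burau kernel and braid relations over the rationals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the kernel of the Burau representation of $\B_n$ for every $n$: two positive braids have the same matrix exactly when they are related by certain quadratic moves on rational vectors. It follows that the Burau image is torsion-free of cohomological dimension $n-1$. For $n=4$ we deduce that the representation is faithful if and only if the group generated by Birman's two matrices is finitely presented. We also show that the recently announced proof of faithfulness for $n=4$ is incorrect.
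\end{abstract}

\section{Introduction}

Let $\B_n$ be the braid group on $n\geq 3$ strands, with standard generators $\sigma_1,\dots,\sigma_{n-1}$, and let $\rho_n:\B_n\to\GL_{n-1}(\Z[t,t^{-1}])$ be the reduced Burau representation. It has the same kernel as the unreduced representation, which we need only in the last section.

The representation $\rho_3$ is faithful, by Magnus--Peluso \cite{MP}. Work of Moody \cite{Moody}, Long--Paton \cite{LP} and Bigelow \cite{Bigelow} shows that $\rho_n$ has a nontrivial kernel once $n\geq5$. The reduction of $\rho_4$ modulo $p$ is unfaithful for $p=2,3$ by Cooper--Long \cite{CL1,CL2}, and for $p=5$ by Gibson--Williamson--Yacobi \cite{GWY}. In July 2026, Bharathram--Birman--Brendle \cite{BBB} announced that $\rho_4$ is faithful, and they single out the description of the kernel and of the image of $\rho_n$ as the remaining open problems. Our main result describes the kernel.

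Let $V=\Q^{n-1}$, with standard basis $e_1,\dots,e_{n-1}$ and the non-symmetric bilinear form
\[
\ip xy=\sum_{i=1}^{n-1}x_iy_i-\sum_{i=1}^{n-2}x_iy_{i+1}.
\]
A {\it letter} is a line in $V$, which we denote by any vector spanning it, and a {\it word} is a finite sequence of letters. A pair of letters $(u,v)$ is {\it compatible} if $\ip vu=0$. Such a pair always spans a plane. A {\it plane move} on a word replaces a compatible pair of consecutive letters by any other compatible pair spanning the same plane. Let $\G_n$ be the group with one generator $[v]$ for each letter and one relation $[u][v]=[u'][v']$ for each such replacement.

\begin{maintheorem}
Two positive braids $\sigma_{i_1}\cdots\sigma_{i_k}$ and $\sigma_{j_1}\cdots\sigma_{j_\ell}$ in $\B_n$ have the same Burau matrix if and only if the words $(e_{i_1},\dots,e_{i_k})$ and $(e_{j_1},\dots,e_{j_\ell})$ are related by a finite sequence of plane moves. Moreover, there is an embedding of $\G_n$ in $\GL_{n-1}(\Q[t,t^{-1}])$ taking $[e_i]$ to $\rho_n(\sigma_i)$ for all $i$.
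\end{maintheorem}

Every braid is a quotient of two positive braids, so this describes all of $\ker\rho_n$, without reference to the variable $t$. If one allows as letters only the {\it roots} $e_i+e_{i+1}+\dots+e_j$, then the plane moves become the relations of the Birman--Ko--Lee presentation of $\B_n$ \cite{BKL}. Thus the Burau kernel consists of the braids that die when these relations are extended from roots to all rational vectors.

\paragraph{Application to the image.} Although $\rho_n$ is unfaithful for $n\geq5$, its image keeps two basic properties of $\B_n$.

\begin{theorem}\label{thm:image}
The group $\rho_n(\B_n)$ is torsion-free and has cohomological dimension $n-1$. In particular, if a nonzero power of a braid lies in $\ker\rho_n$, then so does the braid.
\end{theorem}

\paragraph{Application to four strands.} Let $N\leq\SL_3(\Z[t,t^{-1}])$ be generated by the Burau matrices of
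\[
a=\sigma_1\sigma_3^{-1}\qquad\text{and}\qquad b=\sigma_2a\sigma_2^{-1}.
\]
Birman showed that $\rho_4$ is faithful if and only if these two matrices satisfy no nontrivial relation \cite[Theorem 3.19]{Birman}. We show that it is enough for their relations to follow from finitely many.

\begin{theorem}\label{thm:four}
The following are equivalent.
\begin{enumerate}
\item The Burau representation $\rho_4$ is faithful.
\item The group $N$ is finitely presented.
\item The vector space $H_2(N;\Q)$ is finite-dimensional.
\end{enumerate}
\end{theorem}

We have not been able to decide whether these conditions hold. The question is not settled by \cite{BBB}. The argument given there would show that the unreduced Burau representation at $t=-1$ is injective on Brunnian $4$-braids, and we exhibit a Brunnian braid in its kernel (Proposition~\ref{prop:example}). This refutes the proof in \cite{BBB}, and not the assertion that $\rho_4$ is faithful.

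\paragraph{Strategy of proof.} The matrix $\rho_n(\sigma_i)$ is a complex reflection with eigenvector $e_i$, and the formula for it makes sense with any nonzero $v\in V$ in place of $e_i$. These reflections carry the standard $t$-adic lattice to each of its maximal sublattices exactly once. Words therefore correspond to composition series, and plane moves to the exchanges in the Jordan--H\"older theorem. It follows that $\G_n$ acts simply transitively on lattices, which gives a free action on a Euclidean building. For $n=4$ the building has dimension two, and a relation in $N$ produces a $2$-cycle with infinitely many independent translates.

\paragraph{Earlier work.} The action of $\B_4$ on a building was used by Cooper--Long \cite{CL1,CL2} modulo $p$, and by Alperin--Farb--Noskov \cite{AFN} and Witzel--Zaremsky \cite{WZ} to look for free subgroups of $N$. Calvez--Ito \cite{CI} related Burau matrices to Birman--Ko--Lee normal forms. Groups acting simply transitively on the vertices of a two-dimensional building were studied by Cartwright--Mantero--Steger--Zappa \cite{CMSZ}. The group $\G_n$ is a rational form of the groups that McCammond has proposed attaching to the Brady--Watt order on the orthogonal group \cite{BW}. Our factorization argument adapts to Squier's form \cite{Squier} the classical factorization of polynomial unitary loops into factors of degree one; see Dietzel \cite{Dietzel} for its order-theoretic form. Given the dimension bound, the equivalence of (1) and (2) in Theorem~\ref{thm:four} also follows from Bieri's theorem on normal subgroups in dimension two \cite{Bieri}.

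\paragraph{Outline of the paper.} Section~\ref{sec:refl} introduces the reflections, and Section~\ref{sec:lattices} proves the Main Theorem. Section~\ref{sec:three} recovers the Magnus--Peluso theorem from it. We prove Theorem~\ref{thm:image} in Section~\ref{sec:building} and Theorem~\ref{thm:four} in Section~\ref{sec:four}. Section~\ref{sec:example} contains the example concerning \cite{BBB}.

\section{Rational reflections and plane moves}\label{sec:refl}

Vectors are columns, and $S$ is the matrix with $\ip xy=x^TSy$. It is upper triangular with determinant $1$. For $v\neq0$ we have
\begin{equation}\label{eq:pos}
2\ip vv=v_1^2+(v_1-v_2)^2+\dots+(v_{n-2}-v_{n-1})^2+v_{n-1}^2>0 .
\end{equation}
Hence the form is nondegenerate on every subspace of $V$. Put $J=S+tS^T$. The {\it reflection} in a letter $v$ is the matrix
\[
r_v=I-\frac{vv^TJ}{\ip vv}.
\]
It depends only on the line spanned by $v$, and its entries lie in $\Q[t]$. Since $v^TJv=(1+t)\ip vv$, we have $r_vv=-tv$. As $r_v-I$ has rank one, $\det r_v=-t$.

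The matrix $r_{e_i}$ acts by
\[
e_{i-1}\mapsto e_{i-1}+te_i,\qquad e_i\mapsto-te_i,\qquad e_{i+1}\mapsto e_{i+1}+e_i,
\]
and fixes the other basis vectors. This is the usual reduced Burau matrix, so $r_{e_i}=\rho_n(\sigma_i)$.

For a word $w=(v_1,\dots,v_k)$ we write $r(w)=r_{v_1}\cdots r_{v_k}$. We call $w$ {\it compatible} if $\ip{v_j}{v_i}=0$ whenever $i<j$. In that case the matrix $(\ip{v_i}{v_j})$ is triangular with nonzero diagonal, so the $v_i$ are linearly independent.

Given a subspace $W\subseteq V$, choose a matrix $E$ whose columns are a basis of $W$, and set
\[
R_W=I-E(E^TSE)^{-1}E^TJ .
\]
This does not depend on the basis.

\begin{lemma}\label{lem:product}
If the letters of a compatible word $w$ span $W$, then $r(w)=R_W$. In particular, a plane move on an arbitrary word $w$ does not change $r(w)$.
\end{lemma}

\begin{proof}
We induct on the length, the case of one letter being the definition. Write $w=(w',v)$, and let $E$ have the letters of $w'$ as its columns. Put $G=E^TSE$, $g=E^TSv$ and $q=\ip vv$. Compatibility says that $v^TSE=0$, and so $E^TJv=g$. By induction,
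\[
r(w)=(I-EG^{-1}E^TJ)(I-q^{-1}vv^TJ)
=I-\begin{pmatrix}E&v\end{pmatrix}
\begin{pmatrix}G^{-1}&-q^{-1}G^{-1}g\\0&q^{-1}\end{pmatrix}
\begin{pmatrix}E&v\end{pmatrix}^TJ .
\]
The middle matrix is the inverse of $\left(\begin{smallmatrix}G&g\\0&q\end{smallmatrix}\right)=(E\ \ v)^TS\,(E\ \ v)$, as required.
\end{proof}

Let $d$ be the word $(e_1,\dots,e_{n-1})$, and let $z=d^n$ be its $n$-fold concatenation.

\begin{corollary}\label{cor:center}
We have $r(z)=t^nI$. For every letter $v$ there is a word $w$ with $r_v\,r(w)=t^nI$.
\end{corollary}

\begin{proof}
The word $d$ is compatible, so $r(d)=R_V=tC$ with $C=-S^{-1}S^T$. Thus $C$ is the value of $\rho_n(\sigma_1\cdots\sigma_{n-1})$ at $t=1$. At $t=1$ the representation factors through the symmetric group, where this braid is an $n$-cycle. Hence $C^n=I$.

A compatible word of length $k<n-1$ can be extended on the right to a longer one, since the new letter must satisfy only $k$ linear equations. So $v$ is the first letter of a compatible word $(v,w')$ spanning $V$. Lemma~\ref{lem:product} gives $r_v\,r(w')=r(d)$, and we take $w=w'd^{n-1}$.
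\end{proof}

\section{Lattices and words}\label{sec:lattices}

Let $\OO\subset\Q(t)$ be the discrete valuation ring of functions with no pole at $t=0$. A {\it lattice} is a finitely generated $\OO$-submodule of $\Q(t)^{n-1}$ of full rank. The standard lattice is $L_0=\OO^{n-1}$, and we identify $L_0/tL_0$ with $V$. The {\it colength} of a lattice $L\subseteq L_0$ is the length of $L_0/L$. The lattices of colength one are the preimages of the hyperplanes of $V$.

If $w$ is a word of length $k$, then $r(w)$ has entries in $\OO$ and determinant $(-t)^k$. So $r(w)L_0$ is a sublattice of $L_0$ of colength $k$.

\begin{lemma}\label{lem:onto}
The map $v\mapsto r_vL_0$ is a bijection from letters to lattices of colength one. Every lattice contained in $L_0$ equals $r(w)L_0$ for some word $w$.
\end{lemma}

\begin{proof}
Modulo $t$, the matrix $r_v$ is the projection $y\mapsto y-\ip vy\,v/\ip vv$. So $r_vL_0$ is the preimage of the hyperplane $\{y:\ip vy=0\}$. The form is nondegenerate, so each hyperplane arises from exactly one letter.

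Any lattice $L\subsetneq L_0$ lies in some $r_vL_0$. Then $r_v^{-1}L\subseteq L_0$ has smaller colength than $L$, and the second statement follows by induction.
\end{proof}

We write $w\sim w'$ if the words $w$ and $w'$ are related by plane moves.

\begin{proposition}\label{prop:moves}
For words $w$ and $w'$, the following are equivalent:
\[
\text{\rm(i) } w\sim w';\qquad \text{\rm(ii) } r(w)=r(w');\qquad \text{\rm(iii) } r(w)L_0=r(w')L_0 .
\]
\end{proposition}

\begin{proof}
Lemma~\ref{lem:product} shows that (i) implies (ii), and clearly (ii) implies (iii). Assume (iii), and call the common lattice $L$. Both words have length equal to the colength of $L$. We induct on this length, the case of length zero being trivial.

Write $w=(u,w_1)$ and $w'=(u',w_1')$. If $u=u'$, then $r(w_1)L_0=r(w_1')L_0$, and the induction hypothesis applies.

Suppose that $u\neq u'$, and let $W$ be the plane they span. Choose letters $v,v'$ in $W$ with $\ip vu=0$ and $\ip{v'}{u'}=0$. The pairs $(u,v)$ and $(u',v')$ are compatible and span $W$, so
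\[
r_ur_v=R_W=r_{u'}r_{v'} .
\]
Hence $R_WL_0\subseteq r_uL_0\cap r_{u'}L_0$. By Lemma~\ref{lem:onto}, the lattices $r_uL_0$ and $r_{u'}L_0$ are distinct and of colength one. Their intersection therefore has colength two, and it equals $R_WL_0$.

In particular $L\subseteq R_WL_0$. By Lemma~\ref{lem:onto} there is a word $w_2$ with $L=R_W\,r(w_2)L_0$. Now
\[
r(w_1)L_0=r_u^{-1}L=r(v,w_2)L_0 ,
\]
so $w_1\sim(v,w_2)$ by induction. In the same way $w_1'\sim(v',w_2)$. We conclude that
\[
w\sim(u,v,w_2)\sim(u',v',w_2)\sim w' .\qedhere
\]
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The first statement is a special case of Proposition~\ref{prop:moves}.

By Lemma~\ref{lem:product}, the assignment $[v]\mapsto r_v$ defines a homomorphism on $\G_n$. We must show that it is injective. Write $[w]\in\G_n$ for the product of the letters of a word $w$. By Proposition~\ref{prop:moves}, the equality $r(w)=r(w')$ implies $[w]=[w']$. Applying this to Corollary~\ref{cor:center}, we see that $[z]$ is central in $\G_n$, and that each $[v]^{-1}$ has the form $[z]^{-1}[w]$. So every element of $\G_n$ can be written as $[z]^{-k}[w]$ with $k\geq0$. If this element maps to $I$, then $r(w)=r(z^k)$, and therefore $[w]=[z]^k$.
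\end{proof}

From now on we identify $\G_n$ with the matrix group generated by the reflections $r_v$.

\begin{corollary}\label{cor:free}
The group $\G_n$ acts simply transitively on the set of lattices.
\end{corollary}

\begin{proof}
The scalar matrix $t^nI$ lies in $\G_n$, and a power of it carries any given lattice into $L_0$. So the action is transitive by Lemma~\ref{lem:onto}. Suppose that $g=t^{-nk}r(w)$ fixes $L_0$. Then $r(w)L_0=r(z^k)L_0$, so $r(w)=r(z^k)$ by Proposition~\ref{prop:moves}, and $g=I$.
\end{proof}

For example, a braid of exponent sum zero lies in $\ker\rho_n$ as soon as no negative power of $t$ occurs in its Burau matrix.

\section{Faithfulness for three strands}\label{sec:three}

When $n=3$ there is only one plane, and the extra letters can be removed.

\begin{theorem}[Magnus--Peluso \cite{MP}]
The representation $\rho_3$ is faithful.
\end{theorem}

\begin{proof}
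For a letter $u$, let $\tau(u)$ be the unique letter such that $(u,\tau(u))$ is compatible. The map $\tau$ is a projective transformation that cyclically permutes the roots $e_1$, $e_2$, $e_1+e_2$. It therefore has order three, and by \eqref{eq:pos} it fixes no letter. So there is a map $\pi$ from letters to roots that commutes with $\tau$ and fixes each root.

Put $s(e_1)=\sigma_1$, $s(e_2)=\sigma_2$ and $s(e_1+e_2)=\sigma_1\sigma_2\sigma_1^{-1}$. Then $s(u)\,s(\tau(u))=\sigma_1\sigma_2$ for each root $u$. Hence $[v]\mapsto s(\pi(v))$ respects the defining relations of $\G_3$. By the Main Theorem it gives a left inverse to $\rho_3$.
\end{proof}

When $n=4$, two planes spanned by compatible roots can meet in a letter that is not a root. This happens in the moves
\[
(e_1,\,e_3)\sim(e_1+e_3,\,e_1-e_3),\qquad (e_2,\,e_1+e_2+e_3)\sim(e_1+e_3,\,e_1+2e_2+e_3).
\]
So the preceding argument does not extend, and we turn to geometry.

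\section{The Burau image and the building}\label{sec:building}

We first locate $\G_n$ inside the unitary group. Let a bar denote the substitution $t\mapsto t^{-1}$. Let $U_n$ be the group of $g\in\GL_{n-1}(\Q[t,t^{-1}])$ with $\bar g^TJg=J$. Up to normalization, this is the rational unitary group of Squier's form. Let $A_n\leq U_n$ be the group of constant matrices $g$ with $g^TSg=S$.

\begin{proposition}
We have $U_n=\G_n\rtimes A_n$.
\end{proposition}

\begin{proof}
Put $q=\ip vv$. From $\bar J^T=t^{-1}J$ and $v^TJv=(1+t)q$ we obtain
\[
\bar r_v^TJr_v=J+q^{-1}\bigl(-1-t^{-1}+t^{-1}(1+t)\bigr)Jvv^TJ=J .
\]
So $\G_n\leq U_n$. The group $A_n$ normalizes $\G_n$, since $gr_vg^{-1}=r_{gv}$ for $g\in A_n$. By Corollary~\ref{cor:free}, it remains to see that any $g\in U_n$ fixing $L_0$ is constant. Both $g$ and $J$ lie in $\GL_{n-1}(\OO)$, and hence so does $\bar g^T=Jg^{-1}J^{-1}$. Thus the entries of $g$ involve neither negative nor positive powers of $t$.
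\end{proof}

Let $X_n$ be the Euclidean building of $\SL_{n-1}(\Q(t))$ for the $t$-adic valuation. Its vertices are the homothety classes of lattices, and its simplices come from chains $L\supsetneq L'\supsetneq\dots\supsetneq tL$. We use two standard facts \cite[Sections 6.9 and 11.2]{AB}:
\begin{itemize}
\item $X_n$ is a contractible simplicial complex of dimension $n-2$;
\item a matrix of determinant $1$ that preserves a simplex fixes each of its vertices.
\end{itemize}
Let $\G_n^1$ be the subgroup of $\G_n$ consisting of the matrices of determinant $1$.

\begin{lemma}\label{lem:building}
No nontrivial element of $\G_n^1$ preserves a simplex of $X_n$.
\end{lemma}

\begin{proof}
If $g\in\G_n^1$ preserves a simplex, then $gL=t^mL$ for some lattice $L$ and some $m\in\Z$. Taking determinants gives $m=0$, and then $g=I$ by Corollary~\ref{cor:free}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:image}]
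By Lemma~\ref{lem:building}, the group $\G_n^1$ has a classifying space of dimension $n-2$. The quotient $\G_n/\G_n^1$ is infinite cyclic. So $\G_n$, and with it $\rho_n(\B_n)$, has cohomological dimension at most $n-1$ and is torsion-free \cite[Section VIII.2]{Brown}.

For the lower bound, consider the commuting full twists $(\sigma_1\cdots\sigma_{k-1})^k$ for $2\leq k\leq n$. By Corollary~\ref{cor:center} for $\B_k$, the $k$-th twist acts as $t^k$ on the span of $e_1,\dots,e_{k-1}$. It acts trivially on the quotient by this span. The matrices of these twists are therefore upper triangular, and their diagonals show that they generate a copy of $\Z^{n-1}$.
\end{proof}

\section{Two-cycles in the 4-strand braid group}\label{sec:four}

Let $\psi:\B_4\to\B_3$ be the homomorphism with $\psi(\sigma_1)=\psi(\sigma_3)=\sigma_1$ and $\psi(\sigma_2)=\sigma_2$. We use two classical facts.
\begin{itemize}
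\item The kernel $F$ of $\psi$ is the free group on $a$ and $b$ \cite{Gassner,GL}. Thus $N=\rho_4(F)$.
\item The homomorphism $\B_3\to\SL_2(\Z)$ given by $\sigma_1\mapsto\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\sigma_2\mapsto\left(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix}\right)$ has kernel generated by $(\sigma_1\sigma_2)^6$ \cite[Appendix A]{KT}. So it is injective on the infinite group $[\B_3,\B_3]$ of braids of exponent sum zero.
\end{itemize}
Put $K=\ker\rho_4$ and $Q=\rho_4([\B_4,\B_4])\leq\G_4^1$. Note that $N$ is normal in $Q$.

\begin{lemma}\label{lem:minusone}
The group $Q/N$ is infinite, and $K\subseteq[F,F]$.
\end{lemma}

\begin{proof}
At $t=-1$ the matrices of $\sigma_1,\sigma_2,\sigma_3$ are
\[
\begin{pmatrix}1&1&0\\0&1&0\\0&0&1\end{pmatrix},\qquad
\begin{pmatrix}1&0&0\\-1&1&1\\0&0&1\end{pmatrix},\qquad
\begin{pmatrix}1&0&0\\0&1&0\\0&-1&1\end{pmatrix}.
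\]
They fix $c=e_1+e_3$. In the basis $e_1,e_2$, their action on $\Z^3/\Z c$ is the composition of $\psi$ with the above map to $\SL_2(\Z)$. This action gives a homomorphism $Q\to\SL_2(\Z)$ that kills $N$ and has infinite image.

Now let $\Phi\in K$. Taking determinants shows that $\Phi$ has exponent sum zero. The braid $\psi(\Phi)\in[\B_3,\B_3]$ has trivial image in $\SL_2(\Z)$, so $\psi(\Phi)=1$ and $\Phi\in F$. At $t=-1$ the generators of $F$ act by
\[
a:\ y\mapsto y+y_2\,c,\qquad b:\ y\mapsto y+(y_1+y_2-y_3)\,c .
\]
The two linear functionals here are independent and vanish on $c$. So these matrices form a basis of a free abelian group of rank two, and the kernel of the action of $F$ at $t=-1$ is $[F,F]$.
\end{proof}

\begin{proposition}\label{prop:cycles}
If $H_2(N;\Z)\neq0$, then $H_2(N;\Z)$ is free abelian of infinite rank.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:building}, the quotient $Y=N\backslash X_4$ is a two-dimensional classifying space for $N$, and $Q/N$ permutes its cells freely. There are no $3$-cells, so $H_2(N;\Z)$ is the group of cellular $2$-cycles of $Y$. In particular it is free abelian.

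Let $\zeta$ be a nonzero $2$-cycle. It involves finitely many $2$-cells. As the action is free, any given finite set of $2$-cells meets the support of $g\zeta$ for only finitely many $g\in Q/N$. Since $Q/N$ is infinite, we can choose infinitely many translates of $\zeta$, no two of which share a $2$-cell. These cycles are linearly independent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
If $\rho_4$ is faithful, then $N$ is free of rank two, so (1) implies (2). A finitely presented group has finitely generated second homology, so (2) implies (3).

Assume (3). Then $H_2(N;\Z)=0$ by Proposition~\ref{prop:cycles}. By Lemma~\ref{lem:minusone} we have $N=F/K$ with $K\subseteq[F,F]$, and Hopf's formula gives
\[
0=H_2(N;\Z)=\frac{K\cap[F,F]}{[F,K]}=\frac{K}{[F,K]} .
\]
Thus $K=[F,K]$, and by induction $K$ lies in every term of the lower central series of $F$. Free groups are residually nilpotent, so $K=1$.
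\end{proof}

Witzel--Zaremsky observed that a proof of faithfulness must use the characteristic in an essential way \cite{WZ}. The criterion above uses characteristic zero twice: in the inequality \eqref{eq:pos}, and in the fact that $Q/N$ is infinite.

\section{An example}\label{sec:example}

We close by showing that the proof in \cite{BBB} fails. In this section we follow the notation of that paper. In the disk with five marked points, $\alpha$ is the straight arc from $p_1$ to $p_2$, and $\beta_*^3$ is the standard arc from the boundary to $p_3$. The group $K_m\leq\B_m$ consists of the push-maps of $p_m$, and $f:\B_4\to\B_5$ is the standard inclusion.

For a pure braid $\Psi\in\B_5$, put $\beta=(\beta_*^3)\Psi$ in minimal position with $\alpha$, and let $\iota(\Psi)$ be the number of crossings. The {\it Moody polynomial} is
\[
\Moody_\Psi=\sum_{i=1}^{\iota(\Psi)}\epsilon_it^{k_i},
\]
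where the crossings are listed in order along $\beta$, the number $\epsilon_i=\pm1$ is the sign of the $i$-th crossing, and $k_i$ is its level in the infinite cyclic cover. Two consecutive crossings determine a disk, which contains $|k_{i+1}-k_i|$ marked points \cite[Lemma 3.1]{BBB}. The braid $\Psi$ satisfies the {\it parity condition} if $\epsilon_{i+1}=-\epsilon_i$ exactly when this number is odd.

\begin{lemma}\label{lem:parity}
Suppose that two pure braids $\Psi,\Psi'\in\B_5$ satisfy the parity condition and have the same unreduced Burau matrix at $t=-1$. Then $\iota(\Psi)=\iota(\Psi')$.
\end{lemma}

\begin{proof}
The parity condition says that $\epsilon_i(-1)^{k_i}$ is independent of $i$. So $|\Moody_\Psi(-1)|=\iota(\Psi)$, and likewise for $\Psi'$.

Intersection with the lifts of $\alpha$ is a $\Z[t,t^{-1}]$-linear functional $\lambda$ on the unreduced Burau module. Let $x$ be the class of a lift of the loop that runs out along $\beta_*^3$, circles $p_3$ and returns. The image of this loop under $\Psi$ crosses $\alpha$ twice near each crossing of $\beta$, with opposite signs and with levels differing by one. Hence $\lambda(x\cdot\Psi)=\pm t^k(1-t)\Moody_\Psi$ for some $k$. Setting $t=-1$, we see that $2|\Moody_\Psi(-1)|$ depends only on the matrix of $\Psi$ at $t=-1$.
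\end{proof}

Let $x_1,x_2,x_3$ be the standard free generators of $K_4$, where $x_i$ pushes $p_4$ around $p_i$. Set
\[
y=[[x_1,x_2],x_3],\qquad \Phi_0=[(\sigma_1\sigma_2)^6,\,y].
\]

\begin{proposition}\label{prop:example}
The braid $\Phi_0$ is Brunnian and nontrivial. Let $\Phi$ be any conjugate of $\Phi_0$ in $\B_4$, and let $\Gamma\in K_5$. If $f(\Phi)\Gamma$ and $\Gamma$ both satisfy the parity condition, then $\iota(f(\Phi)\Gamma)=\iota(\Gamma)$.
\end{proposition}

\begin{proof}
Deleting any one strand kills $y$, so $y$ is Brunnian. Brunnian braids form a normal subgroup, so $\Phi_0$ is Brunnian as well.

The central full twist of $\B_4$ equals $(\sigma_1\sigma_2)^3u$, where $u\in K_4$ pushes $p_4$ around the other three points. If $\Phi_0$ were trivial, then $y$ would commute with $u^2$ in the free group $K_4$, and the two would be powers of a common element. This is impossible, because $u$ is nonzero in $H_1(K_4;\Z)$ while $y$ is a nontrivial commutator.

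At $t=-1$, the unreduced Burau matrix of $\sigma_1\sigma_2$ is the direct sum of an identity matrix and
\[
\begin{pmatrix}2&-1&0\\1&0&0\\0&0&1\end{pmatrix}
\begin{pmatrix}1&0&0\\0&2&-1\\0&1&0\end{pmatrix}
=\begin{pmatrix}2&-2&1\\1&0&0\\0&1&0\end{pmatrix}.
\]
The characteristic polynomial $(X-1)(X^2-X+1)$ of this block divides $X^6-1$. So $(\sigma_1\sigma_2)^6$ has the identity matrix at $t=-1$, and so does $f(\Phi)$, which lies in its normal closure. Now apply Lemma~\ref{lem:parity}.
\end{proof}

The proof of \cite[Theorem 6.9]{BBB} asserts that every nontrivial Brunnian $4$-braid has a conjugate $\Phi$ that is a ``proper product'' ending in a certain push-map $\Gamma_1$. For such a braid, \cite[Proposition 6.7]{BBB} asserts that there is $\Gamma\in K_5$ for which $f(\Phi)\Gamma$ and $\Gamma$ satisfy the parity condition and $\iota(f(\Phi)\Gamma)\neq\iota(\Gamma)$. By Proposition~\ref{prop:example}, at least one of these two assertions is false for $\Phi_0$. The obstruction applies to every conjugate and every $\Gamma$, so a different choice of either will not repair the argument.

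\begin{thebibliography}{99}
\bibitem{AB} P. Abramenko and K. S. Brown, {\it Buildings: Theory and Applications}, Springer, 2008.
\bibitem{AFN} R. C. Alperin, B. Farb and G. A. Noskov, A strong Schottky lemma for nonpositively curved singular spaces, {\it Geom. Dedicata} 92 (2002).
\bibitem{BBB} V. Bharathram, J. S. Birman and T. E. Brendle, The Burau representation is faithful for $n=4$, arXiv:2607.05283 (2026).
\bibitem{Bieri} R. Bieri, Normal subgroups in duality groups and in groups of cohomological dimension 2, {\it J. Pure Appl. Algebra} 7 (1976).
\bibitem{Bigelow} S. Bigelow, The Burau representation is not faithful for $n=5$, {\it Geom. Topol.} 3 (1999).
\bibitem{Birman} J. S. Birman, {\it Braids, Links, and Mapping Class Groups}, Princeton Univ. Press, 1974.
\bibitem{BKL} J. S. Birman, K. H. Ko and S. J. Lee, A new approach to the word and conjugacy problems in the braid groups, {\it Adv. Math.} 139 (1998).
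\bibitem{BW} T. Brady and C. Watt, A partial order on the orthogonal group, {\it Comm. Algebra} 30 (2002).
\bibitem{Brown} K. S. Brown, {\it Cohomology of Groups}, Springer, 1982.
\bibitem{CI} M. Calvez and T. Ito, Garside-theoretic analysis of Burau representations, arXiv:1401.2677.
\bibitem{CMSZ} D. I. Cartwright, A. M. Mantero, T. Steger and A. Zappa, Groups acting simply transitively on the vertices of a building of type $\widetilde A_2$, I, {\it Geom. Dedicata} 47 (1993).
\bibitem{CL1} D. Cooper and D. D. Long, A presentation for the image of $\mathrm{Burau}(4)\otimes\Z_2$, {\it Invent. Math.} 127 (1997).
\bibitem{CL2} D. Cooper and D. D. Long, On the Burau representation modulo a small prime, {\it Geom. Topol. Monogr.} 1 (1998).
\bibitem{Dietzel} C. Dietzel, A right-invariant lattice-order on groups of paraunitary matrices, {\it J. Algebra} 524 (2019).
\bibitem{Gassner} B. J. Gassner, On braid groups, {\it Abh. Math. Sem. Univ. Hamburg} 25 (1961).
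\bibitem{GWY} J. Gibson, G. Williamson and O. Yacobi, 4-strand Burau is unfaithful modulo 5, arXiv:2310.02403.
\bibitem{GL} E. A. Gorin and V. Ya. Lin, Algebraic equations with continuous coefficients and some problems of the algebraic theory of braids, {\it Math. USSR-Sb.} 7 (1969).
\bibitem{KT} C. Kassel and V. Turaev, {\it Braid Groups}, Springer, 2008.
\bibitem{LP} D. D. Long and M. Paton, The Burau representation is not faithful for $n\geq6$, {\it Topology} 32 (1993).
\bibitem{MP} W. Magnus and A. Peluso, On a theorem of V. I. Arnol'd, {\it Comm. Pure Appl. Math.} 22 (1969).
\bibitem{Moody} J. A. Moody, The Burau representation of the braid group $B_n$ is unfaithful for large $n$, {\it Bull. Amer. Math. Soc.} 25 (1991).
\bibitem{Squier} C. C. Squier, The Burau representation is unitary, {\it Proc. Amer. Math. Soc.} 90 (1984).
\bibitem{WZ} S. Witzel and M. C. B. Zaremsky, A free subgroup in the image of the 4-strand Burau representation, arXiv:1304.7923.
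\end{thebibliography}

\end{document}
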